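\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\hh}{[\![\hbar]\!]}
\newcommand{\Hz}{\mathsf H^0}
\newcommand{\Ba}{\operatorname{Bar}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\CE}{\operatorname{CE}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}

\title{Quantization of Poisson Hopf algebroids and Lie bialgebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

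\begin{abstract}
We prove that every flat Poisson Hopf algebroid over a regular base can be quantized, and so can every Lie bialgebroid. The first statement holds in $\Q$-linear symmetric monoidal categories and extends the Pulmann--\v Severa quantization of Poisson Hopf algebras from groups to groupoids. The second was conjectured by Xu. The proof rests on the observation that the group generated by a Poisson groupoid is a Poisson group. We quantize a differential graded version of this group and recover the quantum groupoid as a cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Functions on a Poisson groupoid \cite{We} form a Poisson Hopf algebroid $H$, whose base $B$ is the Poisson algebra of functions on the space of objects. To quantize it is to deform it to a Hopf algebroid over a noncommutative base,
$$s\colon B_\hbar\to H_\hbar,\quad t\colon B_\hbar^{op}\to H_\hbar,\quad \Delta\colon H_\hbar\to H_\hbar\otimes_{B_\hbar}H_\hbar,\quad\epsilon\colon H_\hbar\to B_\hbar,$$
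in such a way that
$$hh'-h'h=\hbar\{h,h'\}+O(\hbar^2).$$
The infinitesimal form of the problem starts with a Lie bialgebroid \cite{MX} and asks for a deformation of its enveloping algebra. Xu \cite{Xu} conjectured that it always has a solution.

Over a point these problems were solved by Etingof and Kazhdan \cite{EK} for Lie bialgebras, and by Pulmann and \v Severa \cite{PS} for Poisson Hopf algebras in $\Q$-linear symmetric monoidal categories. The latter paper also treats Hopf algebroids in which $s(B)$ and $t(B)$ are Poisson central. At the other extreme, the case of the pair groupoid is Kontsevich's theorem on star products \cite{Ko}. Triangular Lie bialgebroids were quantized by Xu in the constant rank case and by Calaque \cite{Ca} in general. To our knowledge the general case has remained open. Morand \cite{Mo} found a potential graph-complex obstruction and conjectured that there is no quantization by universal formulas.

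We solve both problems. Every flat Poisson Hopf algebroid over a regular base has a quantization (Theorem \ref{thm:main}). This covers flat affine Poisson groupoids over smooth affine varieties and all Hausdorff Poisson Lie groupoids, and the regularity of the base cannot be dropped. Every Lie bialgebroid has a quantization too (Theorem \ref{thm:xu}), so Xu's conjecture is true. A single algebra $B_\hbar$ serves for all groupoids and algebroids over a given Poisson algebra $B$, and the quantization is functorial over it. We use the finite rank of the Poisson tensor of $B$, and do not claim universality in the sense of \cite{Mo}.

The method has two steps. First we quantize the bar construction of polyvector fields by \cite{PS}. The resulting Hopf algebra $U_\hbar$ acts on a dg algebra $R$ which, after a twist, resolves $B_\hbar$. Then we attach to $H$ a dg Poisson Hopf algebra $K$, whose degree zero part consists of the functions on the group generated by the groupoid. Its quantization $K_\hbar$ maps to $U_\hbar$, and $H_\hbar$ is found in the cohomology of $R\otimes K_\hbar\otimes R$.

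Several ingredients are borrowed. Applying a quantization functor to a bar construction is Tamarkin's idea \cite{Ta1,Ta2}. The reduction to words with at most one vector field, which underlies Theorem \ref{thm:cobar}, is due to Dolgushev, Tamarkin and Tsygan \cite{DTT}. Safronov constructed Poisson brackets and quantum products on two-sided bar constructions \cite{Sa1} and related quasi-Poisson groupoids to 1-shifted Poisson stacks \cite{Sa2}; this picture guided our construction.

\section{Preliminaries}

\subsection{Complexes and flat modules}

We work in a $\Q$-linear abelian symmetric monoidal category $\C$ with unit object $\kk$. We assume that $\C$ has all limits and colimits and that $\otimes$ preserves colimits. The main example is vector spaces over a field $\kk$ of characteristic zero. Any small $\Q$-linear symmetric monoidal category is a full monoidal subcategory of such a $\C$, namely of its linear presheaves with the Day convolution. Formulas with elements stand for identities between morphisms. We use Sweedler's notation $\Delta u=u_1\otimes u_2$, and $\pm$ denotes the Koszul sign. We regard $X\hh$ as the system of the objects $X[\hbar]/\hbar^N$.

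An \emph{equivalence} is a chain map which is a homotopy equivalence of the underlying complexes in $\C$. A $B$-module $X$ is \emph{flat} if $X\otimes_B-$ preserves equivalences. Over a field these are the usual notions of quasi-isomorphism and flatness. In any $\C$, direct summands of the modules $B\otimes Y$ are flat.

When we ``filter'' a complex we use the following form of the perturbation lemma. Let the differential of $X$ be $d_0+d'$, where either $X=\bigoplus_{p\ge0}X_p$ and $d'$ lowers $p$, or $X=\prod_{p\ge0}X_p$ and $d'$ raises $p$, and where $d_0$ preserves $p$. If each $(X_p,d_0)$ is equivalent to an object $Y_p$ placed in degree $0$, then $X$ is equivalent to $\bigoplus Y_p$ or $\prod Y_p$ respectively, by filtered maps and homotopies. Taking cones, a filtered map of such complexes is an equivalence if its associated graded is. For instance, tensoring with a bounded above complex of flat modules preserves equivalences.

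Maps from a dg coalgebra $(K,D)$ to a dg algebra form a dg algebra under convolution, which we write as juxtaposition. Its differential is $\partial\varphi=d\circ\varphi-(-1)^{|\varphi|}\varphi\circ D$. A \emph{twisting cochain} is a map $\tau$ of degree $1$ with $\partial\tau+\tau\tau=0$.

\subsection{Hopf algebroids}

A \emph{bialgebroid} over an algebra $B$ (see \cite{Bo}) is an algebra $H$ with morphisms $s\colon B\to H$ and $t\colon B^{op}\to H$ whose images commute, and with a coalgebra structure on the $B$-bimodule $H$ (where $b\cdot h\cdot b'=s(b)t(b')h$), such that
\begin{gather*}
\Delta(h)(t(b)\otimes1)=\Delta(h)(1\otimes s(b)),\qquad\Delta(hh')=\Delta(h)\Delta(h'),\qquad\Delta(1)=1\otimes1,\\
\epsilon(hh')=\epsilon(h\,s\epsilon(h'))=\epsilon(h\,t\epsilon(h')),\qquad\epsilon(1)=1.
\end{gather*}
Following \cite{Sch}, we call it a \emph{Hopf algebroid} if the Galois maps $h\otimes h'\mapsto h_1\otimes h_2h'$ and $h\otimes h'\mapsto h_1h'\otimes h_2$ are isomorphisms from $H\otimes_{t(B)}H$ and $H\otimes_{s(B)}H$ to $H\otimes_BH$. For commutative $H$ this means that there is an antipode $S_H$. A \emph{deformation} of $H$ is a Hopf algebroid structure on $(B\hh,H\hh)$ over $\kk\hh$ which reduces to the given one.

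\begin{example}\label{ex:CM}
Let $(K,D)$ be a dg bialgebra and $R$ a dg $K$-module algebra. The Connes--Moscovici bialgebroid \cite{CM,Bo} over $R$ is $\E=R\otimes K\otimes R$. Its elements are written as $s(r)t(r')u$, and
\begin{gather*}
u\,s(r)=\pm s(u_1\cdot r)u_2,\qquad u\,t(r)=\pm t(u_2\cdot r)u_1,\\
\Delta(s(r)t(r')u)=\pm s(r)u_1\otimes t(r')u_2,\qquad\epsilon(s(r)t(r')u)=rr'\epsilon(u).
\end{gather*}
Its $n$-th tensor power over $R$ is $\E_n=R\otimes(K\otimes R)^{\otimes n}$.

Let $x\in R^1$ satisfy $dx+x^2=0$, and let $R^x$ be $R$ with the differential $d+[x,\cdot]$. The element $\chi=s(x)-t(x)$ satisfies $d\chi+\chi^2=0$, $\Delta\chi=\chi\otimes1+1\otimes\chi$ and $\epsilon\chi=0$. Both $s$ and $t$ intertwine $[x,\cdot]$ with $[\chi,\cdot]$. Adding $[\chi,\cdot]$ to the differential therefore makes $\E$ a dg bialgebroid over $R^x$. On $K\subset\E$ the new differential is
\begin{equation}\label{dE}
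d_\E u=Du-s(a(u_1))u_2+(-1)^{|u_1||u_2|}t(a(u_2))u_1,
\end{equation}
where $a(u)=(-1)^{|u|}u\cdot x-\epsilon(u)x$. Acting by $u$ on $dx+x^2=0$ shows that $a\colon K\to R^x$ is a twisting cochain.
\end{example}

\subsection{Poisson bialgebras of words}\label{sec:words}

Let $W$ be a graded Poisson algebra without unit, and let $\widehat W=\prod_{n\ge0}W^{\otimes n}$ be the space of series of words $(w_1|\dots|w_n)$. An element of $\widehat W$ is the same as a sequence $y_n\in(\kk\oplus W)^{\otimes n}$ such that the augmentation of any factor takes $y_n$ to $y_{n-1}$. So $\widehat W$ is a limit of Poisson algebras; its product is the quasi-shuffle product. Deconcatenation of words sends $(y_n)_n$ to $(y_{m+n})_{m,n}$ and makes $\widehat W$ a complete Poisson bialgebra, naturally in $W$. The projection $\widehat W\to\kk\oplus W$ is a Poisson morphism.

The bar construction $\Ba(A)=\bigoplus_nA[1]^{\otimes n}$ of a dg algebra $A$ carries the coderivation $D$ for which the projection to $A$ is a twisting cochain. Thus $D(a)=-(da)$, and $D(a|a')=(-1)^{|a|}(aa')$ when $d=0$. Any unit of $A$ is ignored here. If $\Omega$ denotes the reduced cobar construction, then $\Omega\Ba(A)\to A^+$ is an equivalence \cite{LV}, where $A^+$ is $A$ with a unit adjoined. For unital $A$ we have $A^+\cong A\times\kk$.

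If $A$ is a dg Gerstenhaber algebra, take $W=A[1]$ with its Lie bracket and the zero product. Then $\Ba(A)\subset\widehat W$ is a dg Poisson Hopf algebra with the shuffle product \cite{Fr,Sa1}.

\subsection{Quantization of Poisson Hopf algebras}

Fix a rational Drinfeld associator $\Phi$. By \cite[Thm.~5.5]{PS}, a Poisson Hopf algebra $E$ in any $\Q$-linear symmetric monoidal category deforms to a Hopf algebra with the same unit and counit, with product $\star=\sum\hbar^nm_n$ and coproduct $\sum\hbar^n\Delta_n$. The $m_n$ and $\Delta_n$ are universal expressions in the operations of $E$.

We need some details of the construction \cite[\S\S3, 5, 6.2]{PS}. The nerve of $E$ consists of commutative algebras $N(\bullet^n)=E^{\otimes(n-1)}$, functorial for maps of finite sets. For $z\in E$ let $z_{ij}\in N(\bullet^n)$ be its image under the map ${\bullet\bullet}\to\bullet^n$ with values $i,j$. There are also operators $t_{ij}$ (chords), linear in the bracket, which form an infinitesimal braiding with respect to these maps. In particular, a chord annihilates any expression in which one of its ends does not occur. A chord also vanishes if its two ends are merged afterwards, and
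\begin{equation}\label{cross}
(t_{13}+t_{14}+t_{23}+t_{24})(y_{12}z_{34})=0.
\end{equation}
The bracket $\{y,z\}$ is obtained from $t_{23}(y_{12}z_{34})$ by merging $1$ with $3$ and $2$ with $4$.

Let $m\colon{\bullet\bullet}\to\bullet$ be the merging and $\beta$ the symmetry multiplied by $\exp(\hbar t/2)$. Put $\varphi_\pm=(m\otimes m)(\id\otimes\beta^{\pm1}\otimes\id)$, a map from $(\bullet\bullet)(\bullet\bullet)$ to $\bullet\bullet$, with $\Phi$ inserted at each change of parentheses. Then $\varphi_+(y_{12}z_{34})$ is $y\star z$ and $\varphi_-(y_{12}z_{34})$ is the opposite product. The deformed coproduct involves $\Phi$ but not $\beta$.

\begin{lem}\label{lem:PS}
\begin{enumerate}
\item[(a)] $m_n$ and $\Delta_n$ are homogeneous of degree $n$ in the bracket.
\item[(b)] $[y,z]_\star=\hbar\{y,z\}+O(\hbar^3)$, and $\Delta_1=0$.
\item[(c)] If $y$ is primitive in $E$, then $[y,z]_\star=\hbar\{y,z\}$ for all $z$.
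\end{enumerate}
\end{lem}

\begin{proof}
Each chord comes with one $\hbar$, which gives (a). Part (b) holds because $\Phi$ has no linear term and $\varphi_+$, $\varphi_-$ contain the same associators.

For (c), put $\theta=t_{23}+t_{24}$. We claim that
\begin{equation}\label{prim}
t_{12}(y_{12}z_{34})=0,\qquad\theta(y_{12}z_{34})=\{y,z\}_{34}.
\end{equation}
Add a fifth point $0$; this is a split injection on $N$. Primitivity means that $y_{12}=y_{10}+y_{02}$. This gives the first equality. It also shows that $w=\theta(y_{12}z_{34})=\theta(y_{02}z_{34})$ is unchanged when the point $1$ is replaced by $0$. By \eqref{cross} we have $w=-(t_{13}+t_{14})(y_{12}z_{34})$, so $w$ is likewise unchanged when $2$ is replaced by $0$. As $0$ can then be merged with any point, we may replace $1$ by $3$ and $2$ by $4$ in $w$. This kills the term with $t_{24}$ and turns the term with $t_{23}$ into $\{y,z\}_{34}$, proving \eqref{prim}.

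Since $m\beta=m$, the map $\varphi_+$ is $\varphi_-$ preceded by a full turn of the second strand around the last two. This turn is $\exp(\hbar\theta)$ conjugated by $\Phi(\hbar t_{12},\hbar\theta)$. Both $t_{12}$ and $\theta$ annihilate $\{y,z\}_{34}$. By \eqref{prim} the turn therefore sends $y_{12}z_{34}$ to $y_{12}z_{34}+\hbar\,1_{12}\{y,z\}_{34}$. Applying $\varphi_-$ gives (c).
\end{proof}

\section{Quantization of the base}

\subsection{The Hopf algebra of polyvector fields}

\begin{defn}
A commutative algebra $B$ is \emph{regular} if there is a flat $B$-module $T$, acting on $B$ by derivations, such that for every $n\geq1$ the object $\Lambda^nT$ represents alternating $n$-fold derivations of $B$, by $(\xi_1\wedge\dots\wedge\xi_n)(b_1,\dots,b_n)=\det(\xi_ib_j)$.
\end{defn}

Exterior powers are always taken over $B$. Smooth algebras of finite type over a field are regular, and so is $C^\infty(M)$. In any $\C$ the algebra $\kk$ is regular, with $T=0$.

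Let $B$ be a regular Poisson algebra, and let $\pi\in\Lambda^2T$ be the bivector whose Schouten bracket with functions is $[\pi,b]=\{b,\cdot\}$. Then $[\pi,\pi]=0$, and
\begin{equation}\label{pixi}
[\pi,\xi](b,b')=\xi\{b,b'\}-\{\xi b,b'\}-\{b,\xi b'\}\qquad(\xi\in T).
\end{equation}

Let $P=\Ba(\Lambda T)$, where $\Lambda T$ has the zero differential. Give a letter from $\Lambda^wT$ the \emph{weight} $w$. Then $P=\bigoplus P_w$ with $P_0=\Ba(B)$, and the bracket lowers the weight by $1$. By Lemma \ref{lem:PS}(a) we may quantize $P$ with the parameter set equal to $1$. We obtain a dg Hopf algebra $U$, filtered by weight, with $\gr U=P$. By Lemma \ref{lem:PS}(b), elements of weight at most $1$ keep their coproducts, and their commutators are their Poisson brackets.

Let $\n\subset P_1$ be spanned by the words $(\xi|b_1|\dots|b_n)$, $n\geq0$, which \emph{begin} with a vector field. Equivalently, $\n$ consists of those $y\in P_1$ for which $\Delta y-1\otimes y\in P_1\otimes P_0$. Put
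$$C=U/(U\star\n).$$

\begin{lem}\label{lem:C}
$C$ is a dg $U$-module coalgebra containing $P_0$, and $\gr C=P/P\n$. The subalgebra $U'\subset U$ generated by $P_0$ and $\n$ is a dg sub-bialgebra, and $\gr U'=P_0\otimes\Sym\n$.
\end{lem}

\begin{proof}
We have $D\n\subset\n$ and $\Delta\n\subset1\otimes\n+\n\otimes P_0$. Hence $U\star\n$ is a dg coideal and $U'$ is a dg sub-bialgebra. Since $\{P_0,P_0\}=0$, the second description of $\n$ shows that it is closed under the Poisson bracket. So it is a Lie subalgebra of $U$, with enveloping algebra $\mathcal U\n$.

The shuffle product $P_0\otimes\n\to P_1$ is an isomorphism, being triangular with respect to the position of the vector field in a word. Over $\Q$ a shuffle algebra is free commutative on any homogeneous lift of its indecomposables \cite{LV}. Hence $P=\Sym\mathfrak m\otimes\Sym\n$, where $\mathfrak m$ lifts the indecomposables of weight different from $1$. The map $\star\colon\Sym\mathfrak m\otimes\mathcal U\n\to U$ is an isomorphism on the associated graded, and so it is an isomorphism. Therefore $C\cong\Sym\mathfrak m$ and $\gr C=P/P\n$. Finally $U'=P_0\star\mathcal U\n$, because $[\n,P_0]_\star\subset P_0$.
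\end{proof}

The following theorem is where the flatness of $T$ is used.

\begin{thm}\label{thm:cobar}
The inclusions $\Omega P_0\to\Omega C$ and $\Omega U'\to\Omega U$ are equivalences.
\end{thm}

It is proved in \S\ref{sec:pf1}.

\subsection{The base as a module algebra}

Let $U_\hbar$ be the quantization, again with the parameter $1$, of $\Ba(\Lambda T\hh,-\hbar[\pi,\cdot])$. It is $U\hh$ with the differential $D+\hbar\{(\pi),\cdot\}$. The one-letter word $(\pi)$ generates a Poisson Hopf subalgebra with zero bracket, so it stays primitive in $U$ and $(\pi)\star(\pi)=0$. By Lemma \ref{lem:PS}(c) the differential of $U_\hbar$ is $D+\hbar[(\pi),\cdot]_\star$. It follows that $C\hh$, with the differential
$$c\mapsto Dc+\hbar(\pi)\star c,$$
is a dg $U_\hbar$-module coalgebra.

Let $R=R_0\hh$, where $R_0$ is the tensor algebra of $C[-1]$. Give $R$ the differential for which the shift $\iota\colon C\hh\to R$ is a twisting cochain. With the diagonal action, $R$ is a dg $U_\hbar$-module algebra. Put $x_0=\iota(1)$. For $y\in\n$, $\xi\in T$ and $b\in B$, the definition of $C$ gives
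\begin{equation}\label{act}
y\cdot x_0=0,\qquad(\xi)\cdot\iota(b)=\iota(\xi b).
\end{equation}

In $R_0=R/\hbar$ we have $dx_0+x_0^2=0$. The dg algebra $R_0^{x_0}$ is the free product of $\Omega C$ with $\kk\langle x_0\rangle$, in which $x_0$ has the differential $x_0^2$. The augmentation ideal of $\kk\langle x_0\rangle$ is contractible. By Theorem \ref{thm:cobar} we thus have equivalences of dg algebras
\begin{equation}\label{zigR}
B^+\longleftarrow\Omega P_0\longrightarrow R_0^{x_0}.
\end{equation}
The obstructions to extending $x_0$ to a solution $x=x_0+O(\hbar)$ of $dx+x^2=0$ in $R$ are classes of degree $2$ in $R_0^{x_0}$, so they vanish. We fix such an $x$.

Filtering by $\hbar$, we see that $R^x$ is equivalent to its zeroth cohomology $\Hz(R^x)$, which is a deformation of $B^+=B\times\kk$. The unit of $B$ lifts to an idempotent $e$. In any deformation such a lift of a central idempotent is central, since the summands cut out by $e(\cdot)(1-e)$ and $(1-e)(\cdot)e$ vanish modulo $\hbar$; consequently the lift is unique. We define
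$$B_\hbar=e\,\Hz(R^x)\cong B\hh.$$

\subsection{Hopf algebroids from Hopf algebras}

Let $K_\hbar=K\hh$ be a dg bialgebra with a morphism $f\colon K_\hbar\to U_\hbar$. It acts on $R$, and Example \ref{ex:CM} gives a dg bialgebroid $\E$ over $R^x$.

\begin{prop}\label{prop:descend}
Suppose that $\Hz(\E/\hbar)\cong H\times\kk$ as a bialgebroid over $B\times\kk$, where $H$ is a Hopf algebroid over $B$. Suppose also that every $\E_n/\hbar$ is equivalent to its zeroth cohomology, and that the natural map $H^{\otimes_Bn}\times\kk\to\Hz(\E_n/\hbar)$ is an isomorphism. Then $H_\hbar=s(e)\Hz(\E)$ is a deformation of $H$ with the base $B_\hbar$.
\end{prop}

\begin{proof}
Filtering by $\hbar$ gives $\Hz(\E_n)\cong\Hz(\E_n/\hbar)\hh$. A morphism to a module of the form $Y\hh$ is invertible if it is so modulo $\hbar$. Hence $\Hz(\E_n)$ is the $n$-th tensor power of $\Hz(\E)$ over $\Hz(R^x)$, and $\Hz(\E)$ inherits a coassociative coproduct and a counit.

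The complex $\E_2$ is a right dg $\E\otimes\E$-module. It has a commuting left action of $\E$, by multiplication with $\Delta(h)$, and $\Delta(h)=h\cdot(1\otimes1)$. These actions pass to the cohomology and give the compatibility of $\Delta$ with the product. The counit axioms pass to the cohomology directly. The Galois maps are invertible because they are so modulo $\hbar$. Finally $s(e)$ and $t(e)$ lift the same central idempotent, so they are central and equal, and they split off $H_\hbar$.
\end{proof}

We shall check the hypotheses by reducing to the following situation: $\hbar=0$, the coalgebra $K$ consists of words, and $f$ is the projection $f_0\colon K\to P_0$ onto the words with all letters in $B$. Then $a=\iota\circ(f_0-\epsilon)$ takes values in $\Omega P_0$. So \eqref{dE} defines differentials on all three terms of
\begin{equation}\label{zig}
B^+\otimes(K\otimes B^+)^{\otimes n}\longleftarrow\Omega P_0\otimes(K\otimes\Omega P_0)^{\otimes n}\longrightarrow R_0\otimes(K\otimes R_0)^{\otimes n}.
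\end{equation}
On the left it is the differential of a two-sided bar construction. Both arrows are equivalences. Indeed, filter by the number of letters from $B$ in the factors $K$. The differential of $K$ will never raise this number and the terms containing $a$ lower it, so the claim follows from \eqref{zigR}.

\section{Poisson Hopf algebroids and their quantization}

\subsection{Poisson Hopf algebroids}

\begin{defn}
A \emph{Poisson Hopf algebroid} is a commutative Hopf algebroid $H$ over $B$, with Poisson brackets on $H$ and $B$, such that
\begin{enumerate}
\item[(P1)] $s$ is Poisson, $t$ is anti-Poisson, and $\{s(B),t(B)\}=0$;
\item[(P2)] $V=\ker\epsilon$ is closed under the bracket;
\item[(P3)] the pairs $(z,h)$ such that $z\in H\otimes H$ lifts $\Delta h\in H\otimes_BH$ form a Poisson subalgebra of $(H\otimes H)\times H$.
\end{enumerate}
It is \emph{flat} if $H$ is flat over $s(B)$, or equivalently over $t(B)$. A \emph{quantization} is a deformation whose commutators, in $H\hh$ and in $B\hh$, are $\hbar\{\,,\}+O(\hbar^2)$.
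\end{defn}

Condition (P3) says that the graph of the multiplication is coisotropic. For Lie groupoids it implies the other two \cite{We}.

For regular $B$ we define $\rho\colon H\to T$ by $\rho(h)b=\epsilon\{h,s(b)\}$. It satisfies
\begin{equation}\label{rho}
\rho(hh')=\epsilon(h)\rho(h')+\rho(h)\epsilon(h'),\qquad\rho(s(b))=\{b,\cdot\},\qquad\rho(t(b))=0.
\end{equation}
On $V$ it is the action of the Lie algebra $V$ on $H/V=B$, and it vanishes on $V^2$.

\subsection{The Poisson Hopf algebra generated by a groupoid}

Extend the Poisson algebra $V$ to $W=V\oplus B[1]$ by $\{h,b\}=\rho(h)b$. All other brackets and products involving $B[1]$ are zero. In the Poisson bialgebra $\widehat W$ of \S\ref{sec:words}, let the weight of a word be the number of its letters from $V$, and let $F^p$ be the part of weight at least $p$. Then $F^p$ is an ideal and $\{F^p,\widehat W\}\subset F^{p-1}$. We regard $\widehat W$ as the pro-object $(\widehat W/F^p)_p$, so tensor products with it are completed.

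Let $p\colon\widehat W\to\kk\oplus V\to H$ and $\sigma\colon\widehat W\to B$ be the projections, of degrees $0$ and $1$. The map $p$ is a Poisson morphism. Define a coderivation $D$ of $\widehat W$ by
\begin{equation}\label{defD}
\partial\sigma=-\sigma\sigma,\qquad\partial p=-s(\sigma)\,p+p\,t(\sigma).
\end{equation}
Its components are $(b)\mapsto s(b)-t(b)$, $(b|b')\mapsto bb'$, $(b|h)\mapsto s(b)h$ and $(h|b)\mapsto-h\,t(b)$. From \eqref{defD} we get $\partial^2\sigma=\partial^2p=0$, so $D^2=0$. Put
$$q=(p\otimes_Bp)\Delta-\Delta p\colon\widehat W\to H\otimes_BH,\qquad K=\ker\bigl((\id\otimes q\otimes\id)\Delta^{(3)}\bigr),$$
where $\Delta^{(3)}$ is the iterated coproduct. In degree $0$, an element of $K$ is a function of a string of arrows, composable or not, which is unchanged when a unit is deleted or two composable neighbours are composed.

\begin{thm}\label{thm:K}
Let $H$ be a flat Poisson Hopf algebroid over a regular algebra $B$.
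\begin{enumerate}
\item[(i)] $K$ is a dg Poisson Hopf algebra, and $K^0\to\kk\oplus V$ is a split epimorphism.
\item[(ii)] With $v=\rho\circ p$, we have on $K$, for $b\in B$,
\begin{equation}\label{pb}
\{p,s(b)\}=s(v(b))\,p,\qquad\{p,t(b)\}=p\,t(v(b)).
\end{equation}
\item[(iii)] The substitution of letters $h\mapsto\hbar\rho(h)$, $b\mapsto b$ is a morphism of dg Poisson Hopf algebras
$$f\colon(K\hh,\hbar\{\,,\})\to\Ba(\Lambda T\hh,-\hbar[\pi,\cdot]).$$
\item[(iv)] The maps $s$, $t$ and $(p,\epsilon)\colon K\to H\times\kk$ induce equivalences
$$B^+\otimes(K\otimes B^+)^{\otimes n}\to H^{\otimes_Bn}\times\kk.$$
\end{enumerate}
\end{thm}

It is proved in \S\ref{sec:pf2}.

\subsection{Quantization of Poisson Hopf algebroids}

\begin{thm}\label{thm:main}
Let $B$ be a regular Poisson algebra in $\C$. Every flat Poisson Hopf algebroid $H$ over $B$ has a quantization $H_\hbar$ with the base $B_\hbar$. It is functorial for morphisms which are the identity on $B$.
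\end{thm}

\begin{proof}
Let $K_\hbar$ be the quantization of $K$ in the category of pro-complexes. By Theorem \ref{thm:K}(iii) and Lemma \ref{lem:PS}(a), $f$ is a morphism of dg bialgebras $K_\hbar\to U_\hbar$. Modulo $\hbar^N$ it vanishes on $F^N$, so the completed bialgebroid $\E$ is defined.

Modulo $\hbar$ we have $f=f_0$. Filter by weight and use \eqref{zig} in each weight, and then apply Theorem \ref{thm:K}(iv). This connects $\E_n/\hbar$ with $H^{\otimes_Bn}\times\kk$ by three equivalences. For $n=1$ they are morphisms of dg bialgebroids, where $K$ acts on $B^+$ by the counit. Indeed, $\Omega P_0\subset R_0$ is $K$-stable. The projection $\Omega P_0\to B^+$ is equivariant, because $\Omega P_0$ lies in degrees $\le0$ and the augmentation ideal of $P_0$ in degrees $<0$. The map to $H\times\kk$ respects coproducts because $q$ vanishes on $K$. For general $n$ the equivalences are tensor powers of these. So Proposition \ref{prop:descend} gives a deformation $H_\hbar$, which is functorial in $H$.

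Let $\hbar\{\,,\}'$ be the leading term of its commutator. We compute modulo $\hbar^2$. For $u\in K^0$ we have $Du=0$ and $f(u)=\epsilon(u)+\hbar(v(u))$. By \eqref{act},
$$a(u)=\hbar(v(u))\cdot x_0=0.$$
By \eqref{dE}, the subalgebra $K_\hbar^0\subset\E$ thus consists of cocycles. We get an algebra morphism $K^0_\hbar/\hbar^2\to H_\hbar/\hbar^2$ lifting $p$. As $p$ is Poisson, $\{\,,\}'=\{\,,\}$ on $V\otimes V$.

Next let $\tilde b\in R^x$ be a cocycle lifting $\iota(b)$. In $\E$ we have
$$[u,s(\tilde b)]=\hbar\,s\bigl((v(u_1))\cdot\iota(b)\bigr)u_2.$$
By \eqref{act} and \eqref{pb} this says that $\{p(u),s(b)\}'=\{p(u),s(b)\}$. So the brackets agree on $V\otimes s(B)$. Both vanish on $t(B)\otimes s(B)$, and $s(b)-t(b)\in V$, so they agree on $s(B)\otimes s(B)$ too. Since $H=V\oplus s(B)$ and $s$ is injective, they agree on $H$ and on $B$.
\end{proof}

\begin{rem}
For $B=\kk$ we have $K^0=H$, and $K^0_\hbar\to H_\hbar$ is an isomorphism, so we get back the quantization of \cite{PS}. Some hypothesis on $B$ is necessary. Mathieu \cite{Ma} found finite-dimensional Poisson algebras $B$ with no quantization, and for these the flat Poisson Hopf algebroid $B\otimes B$ of the pair groupoid has none either.
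\end{rem}

\begin{cor}
Let $G\rightrightarrows M$ be a Poisson Lie groupoid (Hausdorff and second countable). Then $(C^\infty(M),C^\infty(G))$ has a quantization with continuous structure maps, tensor products being completed.
\end{cor}

\begin{proof}
Let $\C$ be the category of presheaves on nuclear Fr\'echet spaces. Vector fields form a finitely generated projective module over $B=C^\infty(M)$, and $B$ is regular in $\C$. The action map $B\otimes H=C^\infty(M\times G)\to H=C^\infty(G)$ is the restriction to the graph of the source map. Since the source map is a submersion, a neighbourhood of its graph retracts onto the graph over $M$. With a cut-off function this gives a continuous $B$-linear section. So $H$ is a direct summand of $B\otimes H$, and likewise for the target. Hence $H$ is flat, and the cokernels defining $H^{\otimes_Bn}$ split. They can thus be computed in Fr\'echet spaces, where they are the smooth functions on composable strings. Now Theorem \ref{thm:main} applies.
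\end{proof}

\section{Proofs of the resolution theorems}

\subsection{The cobar constructions (proof of Theorem \ref{thm:cobar})}\label{sec:pf1}

Filter by weight. By Lemma \ref{lem:C} it suffices to treat $\Omega P_0\to\Omega(P/P\n)$ and $\Omega(P_0\otimes\Sym\n)\to\Omega P$. Let $\h=\bigoplus\h_w$ be the dg Lie coalgebra of indecomposables of $P$. The four Hopf algebras
$$E=P_0,\quad P/P\n,\quad P_0\otimes\Sym\n,\quad P$$
are free commutative on their indecomposables
$$\mathfrak e=\h_0,\quad\h/\h_1,\quad\h_0\oplus\h_1,\quad\h.$$
The natural map from $\Omega E$ to the Chevalley--Eilenberg algebra $\CE(\mathfrak e)=\Sym(\mathfrak e[-1])$ is an equivalence. To see this, filter by the total length of words, which removes $D$, and then, in each length, by the polynomial degree. What remains is the Koszul equivalence $\Omega\Sym\mathfrak e\to\Sym(\mathfrak e[-1])$ for primitive generators. We may therefore replace $\Omega$ by $\CE$. We also learn that $\CE(\h)\to(\Lambda T)^+$ is an equivalence, because $\Omega P\to(\Lambda T)^+$ is one.

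Put $\tilde B=\CE(\h_0)$. For $w\ge1$ let $J_w=\tilde B\otimes\h_w[-1]$ be the Chevalley--Eilenberg complex of the $\h_0$-comodule $\h_w[-1]$. Filtering $\h_w$ by length shows that $J_w\otimes_{\tilde B}-$ preserves equivalences. The number of factors of positive weight filters $\CE(\h)$, finitely in each weight, with
\begin{equation}\label{grCE}
\gr\CE(\h)=\Sym_{\tilde B}(J_1\oplus J_2\oplus\cdots).
\end{equation}

In weights $0$ and $1$ we find that $\tilde B\to B^+$ and $J_1\to T[-1]$ are equivalences. Hence so is $J_1\otimes_{\tilde B}B^+\to T[-1]$. As $T$ is flat, it follows by induction that the $w$-th tensor power of $J_1$ over $\tilde B$ maps by an equivalence to that of $T[-1]$ over $B$. Taking symmetric parts, $\Sym^w_{\tilde B}J_1\to\Lambda^wT[-w]$ is an equivalence. So the subcomplex $\CE(\h_0\oplus\h_1)=\Sym_{\tilde B}J_1$ of $\CE(\h)$ is equivalent to the whole. This is the second claim.

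We now show by induction that $J_w$ is contractible for $w\ge2$. The weight $w$ part of $\CE(\h)/\Sym_{\tilde B}J_1$ is contractible. By \eqref{grCE} it has the quotient $J_w$, and the graded pieces of the kernel are sums of terms containing a factor $J_i$ with $2\le i<w$. These are contractible, and hence so is $J_w$. Therefore $\gr\CE(\h/\h_1)=\Sym_{\tilde B}(J_2\oplus J_3\oplus\cdots)$ is equivalent to $\tilde B$. This is the first claim. \qed

\subsection{The Hopf algebra $K$ (proof of Theorem \ref{thm:K})}\label{sec:pf2}

We first determine the size of $K$. The bimodules $V$ and $I=\ker(B\otimes B\to B)$ are flat on each side, being one-sided direct summands of $H$ and $B\otimes B$.

\begin{lem}\label{lem:size}
$K$ is a filtered direct summand of $\widehat W$, and the kernel defining it is preserved by tensor products. It is isomorphic, as a filtered object, to $\prod_p\gr^pK$. The object $\gr^pK$ is obtained from the words of weight $p$ by replacing $V\otimes V$ with $V\otimes_BI\otimes_BV$ at every pair of adjacent letters from $V$.
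\end{lem}

\begin{proof}
Let $A=\bigoplus_{n\ge1}V^{\otimes_Bn}[-n]$ be the dg algebra of normalized groupoid cochains of positive degree. Its product is concatenation, and $dh=1\otimes h-\Delta h+h\otimes1$ for $h\in V$. Add to $A$ a copy of $B$ with zero products and zero differential. Let $X$ be the bar construction of $A\oplus B$, completed with respect to the number of factors $V$. Grade it by $\sum(n_i-1)$, where the letters from $A$ have degrees $n_i$. Then $X^0=\widehat W$. The only nonzero components of $q$ are $q(h)=dh$ and $q(h|h')=h\otimes_Bh'$, so $K=\ker(X^0\to X^1)$.

Filter $X$ by the number of factors $V$. In $\gr X$ only the product of $A$ survives. Each maximal run of factors $V$ contributes the complex
$$V\otimes_BY\otimes_BV\otimes_B\dots\otimes_BY\otimes_BV,\qquad Y=(B\otimes B\to B).$$
The inclusion $I\to Y$ is an equivalence, and by flatness we can replace the factors $Y$ by $I$ one at a time. So $\gr X$ is equivalent to the object described in the lemma, placed in degree $0$. The perturbation lemma shows that $0\to K\to X^0\to X^1\to\cdots$ is split exact by filtered maps, and identifies $K$ as stated.
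\end{proof}

In particular $K^0\to\kk\oplus V$ is a split epimorphism.

\subsubsection*{The Poisson Hopf structure}
By coassociativity and Lemma \ref{lem:size}, $K$ is a subcoalgebra, and $q$ vanishes on it. By (P3), $\ker q$ is a Poisson subalgebra of $\widehat W$. By flatness $q$ is a split epimorphism onto $V\otimes_BV$. So $K$ is the preimage of $\widehat W\otimes\ker q\otimes\widehat W$ under the Poisson morphism $\Delta^{(3)}$, and it is a Poisson subalgebra.

Let $S$ reverse words and act on letters by $S_H$ on $V$ and by $-1$ on $B[1]$. It preserves $K$. The map $\psi(u)=u_1S(u_2)$ on $K$ satisfies $\sigma\psi=0$ and, since $q=0$, also $p\psi=\epsilon$. So $\psi$ has no one-letter component. From $\Delta\psi(u)=\pm u_1S(u_3)\otimes\psi(u_2)$ we see that it has no component of positive length. Hence $\psi=\epsilon$. The same argument applies to $S(u_1)u_2$, so $S$ is an antipode.

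\subsubsection*{Proof of (ii)}
For $u\in K$, apply (P3) to the pairs $(p(u_1)\otimes p(u_2),p(u))$ and $(s(b)\otimes1,s(b))$. We get
$$\Delta\{p(u),s(b)\}=\{p(u_1),s(b)\}\otimes_Bp(u_2),$$
and $\epsilon\otimes\id$ gives the first identity of \eqref{pb}. The second is obtained in the same way from $(1\otimes t(b),t(b))$, using $\epsilon\{h,t(b)\}=\epsilon\{h,s(b)\}$ for $h\in V$, which follows from (P2).

We need two more identities on $K$. Applying $\rho$ to \eqref{defD} and using \eqref{rho},
\begin{equation}\label{dv}
\partial v=-\{\sigma,\cdot\}-\sigma v+v\sigma.
\end{equation}
Expanding the Jacobi identity for $p$, $s(b)$, $s(b')$ by \eqref{pb} and applying $\epsilon$,
\begin{equation}\label{vv}
v\{b,b'\}-\{v(b),b'\}-\{b,v(b')\}=v(b)v(b')-v(b')v(b).
\end{equation}

\subsubsection*{The differential}
From \eqref{defD} we get $\partial q=-(s(\sigma)\otimes1)q+q(1\otimes t(\sigma))$. So $qD$ vanishes on $K$, and as $D$ is a coderivation, $DK\subset K$.

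It remains to show that $D$ is a derivation of the product $m$ and of the bracket. Its failure $Z\colon K\otimes K\to K$ to be one (first for the product, then for the bracket) satisfies $\Delta Z=(Z\otimes m+m\otimes Z)\Delta$ and $\epsilon Z=0$. By induction on the length of words, $Z$ vanishes as soon as $pZ$ and $\sigma Z$ do.

For a map $\varphi$ on $K$ put $\varphi'=\varphi\otimes\epsilon$ and $\varphi''=\epsilon\otimes\varphi$. Under convolution, primed maps commute with doubly primed ones in the graded sense. Composing $p$ and $\sigma$ with the product gives $p'p''$ and $\lambda=\sigma'+\sigma''$. Composing them with the bracket gives
$$\Pi=\{p',p''\},\qquad\Sigma=v'(\sigma'')-v''(\sigma').$$
By \eqref{defD}, the identities to be proved are
\begin{gather*}
\partial(p'p'')=-s(\lambda)p'p''+p'p''t(\lambda),\qquad\partial\lambda=-\lambda\lambda,\\
\partial\Pi=-s(\lambda)\Pi+\Pi\,t(\lambda)-s(\Sigma)p'p''+p'p''t(\Sigma),\qquad\partial\Sigma=-\lambda\Sigma-\Sigma\lambda.
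\end{gather*}
The first line is immediate. The Leibniz rule gives
\begin{multline*}
\partial\Pi=-s(\lambda)\Pi+\Pi\,t(\lambda)-\{s(\sigma'),p''\}p'-\{p',s(\sigma'')\}p''\\+p'\{t(\sigma'),p''\}+p''\{p',t(\sigma'')\},
\end{multline*}
and \eqref{pb} turns the last four terms into $-s(\Sigma)p'p''+p'p''t(\Sigma)$. By \eqref{dv} and \eqref{defD},
$$\partial\bigl(v'(\sigma'')\bigr)=-\{\sigma',\sigma''\}-\lambda\,v'(\sigma'')-v'(\sigma'')\,\lambda,$$
and the same holds with the primes exchanged. As $\sigma$ is odd, $\{\sigma',\sigma''\}=\{\sigma'',\sigma'\}$. Subtracting gives the formula for $\partial\Sigma$, and (i) is proved.

\subsubsection*{Proof of (iii)}
The substitution is a Poisson morphism from $(W\hh,\hbar\{\,,\})$ to $\Lambda T[1]\hh$ with the zero product. By \S\ref{sec:words}, $f$ is a morphism of Poisson bialgebras. In each degree and modulo $\hbar^N$ it produces words of bounded length. It commutes with the differentials if and only if its projection $\sigma+\hbar v$ is a twisting cochain with values in $(\Lambda T\hh,-\hbar[\pi,\cdot])$. The components of this condition in $B$, $T$ and $\Lambda^2T$ are the first equation of \eqref{defD}, equation \eqref{dv} and, in view of \eqref{pixi}, equation \eqref{vv}.

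\subsubsection*{Proof of (iv)}
The projection $\Omega P_0\to B^+$ takes $a$ to $\sigma$. Comparing \eqref{dE} with \eqref{defD} shows that the map in (iv) is a chain map. It is filtered if $H\times\kk$ is given the filtration $H\times\kk\supset V\supset0$.

Let $\mathcal B=B^+\otimes P_0\otimes B^+$ be the bar resolution of the bimodule $B^+$, and let $\mathcal B'$ be the contractible complex $\ker(\mathcal B\to B^+)$. Both are bounded above and flat on each side. By Lemma \ref{lem:size}, $\gr^p(B^+\otimes K\otimes B^+)$ is $\mathcal B$ for $p=0$, and for $p\geq1$ it is
$$\mathcal B\otimes V\otimes\mathcal B'\otimes V\otimes\dots\otimes\mathcal B'\otimes V\otimes\mathcal B,$$
with $p$ factors $V$ and tensor products over $B^+$. These complexes map by equivalences to $B^+$ for $p=0$, to $V$ for $p=1$, and to $0$ for $p\ge2$. This proves (iv) for $n=1$. By flatness the tensor powers of these equivalences over $B^+$ are again equivalences, which proves it for all $n$. \qed

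\section{Lie bialgebroids}

Let now $\C$ be the category of vector spaces over a field of characteristic zero, and let $B$ be regular. A \emph{Lie bialgebroid} over $B$ is a flat Lie--Rinehart algebra $L$, with anchor $\rho\colon L\to T$, together with a derivation $\delta$ of degree $1$ of the Gerstenhaber algebra $\Lambda L$ such that $\delta^2=0$. For sections of a vector bundle over a manifold this is the notion of \cite{MX}, in the form given in \cite{KS}.

The formula $\{b,b'\}=\rho(\delta b)b'$ defines a Poisson bracket on $B$. It is skew because $\delta[b,b']=0$, and it satisfies the Jacobi identity because $\delta\{b,b'\}=[\delta b,\delta b']$. The morphism of Gerstenhaber algebras $\rho\colon\Lambda L\to\Lambda T$ takes $\delta$ to $[\pi,\cdot]$. On $B$ this is the definition of $\pi$. On $L$ it follows because a bivector is determined by its brackets with functions.

The enveloping algebra $\mathcal U_BL$ is a Hopf algebroid with $s=t$, in which $L$ is primitive. Following Xu \cite{Xu}, a deformation of it is a \emph{quantization} of $L$ if
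$$s(b)-t(b)=\hbar\,\delta b+O(\hbar^2),\qquad\Delta\tilde\xi-\tilde\xi\otimes1-1\otimes\tilde\xi=\hbar\,\Delta^1\xi+O(\hbar^2)$$
with $\Delta^1\xi-(\Delta^1\xi)^{op}=\delta\xi$. Here $b\in B$, $\tilde\xi$ is a lift of $\xi\in L$, and $\eta\wedge\zeta$ is identified with $\eta\otimes\zeta-\zeta\otimes\eta$. Changing the lift changes $\Delta^1\xi$ by a symmetric tensor.

\begin{thm}\label{thm:xu}
Every Lie bialgebroid over a regular algebra $B$, in particular every Lie bialgebroid over a manifold, has a quantization with the base $B_\hbar$. It is functorial for morphisms which are the identity on $B$.
\end{thm}

\begin{proof}
Let $K_\hbar$ be the quantization with the parameter $1$ of $\Ba(\Lambda L\hh,-\hbar\delta)$. As for $U_\hbar$, it exists because of the grading by weight, and in weights at most $1$ its coproduct and commutator are the classical coproduct and bracket. The anchor induces $f\colon K_\hbar\to U_\hbar$, so we get a dg bialgebroid $\E$, functorially in $L$.

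We first work modulo $\hbar$. Filter $\E_n$ by the weight in the factors $K$. The associated graded is the right-hand term of \eqref{zig} for $K=\Ba(\Lambda L)$. For $n=1$ the left-hand term computes
$$\operatorname{Tor}^{(\Lambda L)^+}(B^+,B^+)=\Sym_BL\times\kk,$$
which lies in total degree $0$, monomials being represented by shuffle products of one-letter words. (This is Koszul duality for free $L$ of finite rank, and a flat module is a filtered colimit of such.) By flatness, for general $n$ we get the $n$-th tensor power over $B^+$. So $\E_n/\hbar$ has cohomology only in degree $0$, it is the $n$-th tensor power of $\Hz(\E/\hbar)$, and $\gr\Hz(\E/\hbar)=\Sym_BL\times\kk$.

For $\xi\in L$ and $b\in B$, \eqref{act} gives $a(\xi)=a(\xi|b)=0$, while $a(b)=\iota(b)$. By \eqref{dE} the words $(\xi)$ are primitive cocycles. Their classes satisfy
$$s(b)=t(b),\quad(b\xi)=t(b)(\xi),\quad[(\xi),(\eta)]=([\xi,\eta]),\quad[(\xi),s(b)]=s(\rho(\xi)b).$$
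The first two relations come from $d_\E(b)$ and $d_\E(\xi|b)$, the third holds in $K$, and the fourth follows from \eqref{act}. We get a morphism of bialgebroids $\mathcal U_BL\times\kk\to\Hz(\E/\hbar)$. It is an isomorphism on the associated graded, since $\Sym_BL$ maps onto $\gr\mathcal U_BL$. Proposition \ref{prop:descend} now gives a deformation of $\mathcal U_BL$.

To find its classical limit we work modulo $\hbar^2$. In $K_\hbar$ we have $D(b)=\hbar(\delta b)$. Since $a$ is a twisting cochain, the differential of $\tilde b=a(b)$ is $-\hbar\,a(\delta b)=0$. So $\tilde b$ is a cocycle lifting $\iota(b)$. By \eqref{dE},
$$d_\E(b)=\hbar(\delta b)-s(\tilde b)+t(\tilde b),$$
which is the first condition.

For the second, write $\delta\xi=\sum\eta_i\wedge\zeta_i$ and put $u=(\xi)+\hbar\sum(\eta_i|\zeta_i)$. Then $Du=0$ and
$$\Delta u=u\otimes1+1\otimes u+\hbar\sum(\eta_i)\otimes(\zeta_i).$$
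Here the correction $\Delta_2(\eta_i|\zeta_i)$ is absent: it has weight and degree $0$, so it is a multiple of $1\otimes1$, and it vanishes by the counit axiom. Again $a(u)$ is a cocycle. It has degree $1$ and is divisible by $\hbar$, so by \eqref{zigR} it is the differential of some $\hbar r$. By \eqref{dE},
$$\tilde\xi=u+\hbar\bigl(s(r)-t(r)\bigr)$$
is a cocycle lifting $(\xi)$. As $s(r)-t(r)$ is primitive, $\Delta^1\xi=\sum\eta_i\otimes\zeta_i$, as required.
\end{proof}

For $B=C^\infty(M)$ one wants the base to be a star product in the usual sense. This can be arranged.

\begin{prop}
The element $x$ and the identification $B_\hbar\cong B\hh$ can be chosen so that the product of $B_\hbar$ is a series of bidifferential operators.
\end{prop}

\begin{proof}
For a dg bialgebra $E$ the spaces $E^{\otimes n}$ form an operad with multiplication. So the augmentation ideal of $\Omega E$, shifted by one, is a dg Lie algebra $\mathfrak g(E)$ \cite{GV}. It maps to the Hochschild cochains of any dg $E$-module algebra, with $u^1\otimes\dots\otimes u^n$ acting by $(r_1,\dots,r_n)\mapsto\pm(u^1\cdot r_1)\cdots(u^n\cdot r_n)$.

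The element $\hbar(\pi)\in\mathfrak g(U)\hh$ is Maurer--Cartan, and it deforms $R_0$ to $R$. A quasi-isomorphism of dg Lie algebras induces a bijection on gauge classes of formal Maurer--Cartan elements \cite[\S4]{Ko}. By Theorem \ref{thm:cobar}, $\hbar(\pi)$ is thus gauge equivalent to some $F\in\hbar\,\mathfrak g(U')\hh$. This $F$ deforms $R_0$ to an $A_\infty$-algebra $R_F$. The gauge equivalence gives an $A_\infty$-isomorphism $R_F\to R$ which is the identity modulo $\hbar$ and has finitely many components modulo each $\hbar^N$.

The algebras $U'$ and $\Omega P_0$ lie in degrees $\le0$. By Lemma \ref{lem:C} and its proof, $U'$ preserves $\Omega P_0$, and its augmentation ideal maps $x_0$ into $\Omega P_0$. So any component of $F$, evaluated on copies of $x_0$ and on elements $r_i\in\Omega P_0$, lies in $\Omega P_0$ and has degree at most $\sum|r_i|$. This has three consequences. The element $x_0$ is Maurer--Cartan in $R_F$. The space $\Omega P_0\hh$ is an $A_\infty$-subalgebra of the twisted algebra $R_F^{x_0}$. The differential of this subalgebra is undeformed.

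Take for $x$ the image of $x_0$ in $R$. By \eqref{zigR}, the algebra $\Hz(R^x)$ is the cohomology $B^+\hh$ of this subalgebra. For degree reasons each correction to its product is a finite sum of terms $c\,(u\cdot b)(u'\cdot b')$, where $c\in B^+$ and $u,u'$ have degree $0$ and lie in the augmentation ideal of $U'$. Such $u,u'$ are polynomials without constant term in the words $(\xi)$, $\xi\in T$. By \eqref{act} they act on $B$ by differential operators which annihilate constants. In particular $e$ is the unit of $B$, and $B_\hbar=B\hh$.
\end{proof}

We have only considered symmetric categories, whereas \cite{PS} also allows an infinitesimal braiding on $\C$. We do not know whether Theorem \ref{thm:main} extends to that setting.

\end{document}
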